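\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ov}{\overline}

\title{Optimal bounds for small fractional parts of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A classical problem in Diophantine approximation asks how close to an integer a real quadratic form in $n$ variables can be made, using a non-zero integer vector of size at most $N$. In general one cannot do better than $N^{-2}$. Schinzel, Schlickewei and Schmidt obtained $N^{-2+\eps}$ when $n$ is large in terms of $\eps$, but the exponent $2$ had not been reached for any fixed $n$. We prove the optimal bound $O(N^{-2})$ for all $n\geq103$. More generally, any $h$ real quadratic forms in $n\geq 38h+65$ variables can be brought simultaneously within $O(N^{-2/h})$ of integers. This is sharp up to a constant depending only on $h$. We give applications to systems of quadratic congruences with arbitrary moduli and to the existence of infinitely many good approximations.
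\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The small fractional parts problem}

Let $Q_1,\dots,Q_h$ be quadratic forms in $n$ variables with real coefficients. The \emph{small fractional parts problem} asks for which $\sigma>0$ one has
\begin{equation}\label{eq:problem}
\min_{\substack{x\in\Z^n\\ 0<|x|\leq N}}\ \max_{1\leq i\leq h}\|Q_i(x)\|\lesssim N^{-\sigma}
\end{equation}
for all $N\geq1$, uniformly in the coefficients. Here $|x|$ is the maximum norm, and $\|\cdot\|$ is the distance in this norm to the nearest integer or integer vector. We write $|\cdot|_2$ for Euclidean norms and put $e(\alpha)=e^{2\pi i\alpha}$. The notation $A\lesssim B$ means that $A\leq CB$, where $C$ may depend on the dimensions involved and on $\eps$ when it appears, but never on the forms. We write $A\approx B$ when $A\lesssim B\lesssim A$.

For linear forms the corresponding problem is solved by Dirichlet's theorem, and the exponent $n/h$ grows with the number of variables. For quadratic forms it does not. If each $Q_i$ is a multiple of $x_1^2+\dots+x_n^2$, then only $O(N^2)$ values compete in \eqref{eq:problem}, and it follows that $\sigma\leq 2/h$ however large $n$ is. The question is whether this is the only obstruction once there are enough variables.

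\subsection{The Schinzel--Schlickewei--Schmidt theorem}

Suppose first that $h=1$. For $n=1$, Heilbronn \cite{Hei48} proved \eqref{eq:problem} for every $\sigma<1/2$, and Zaharescu \cite{Zah95} for every $\sigma<4/7$. Danicic \cite{Dan58} obtained every $\sigma<n/(n+1)$ in $n$ variables. Schinzel, Schlickewei and Schmidt \cite{SSS80} went much further by bringing in small solutions of quadratic congruences. They showed that for each $\eps>0$ there is $n_0(\eps)$ such that
\begin{equation}\label{eq:SSS}
\min_{0<|x|\leq N}\|Q(x)\|\lesssim N^{-2+\eps}\qquad\text{whenever } n\geq n_0(\eps).
\end{equation}
Better exponents for a given $n$ were found by Baker and Harman \cite{BH82} and by Heath-Brown \cite{HB91}. For several forms, the work of Baker \cite{Bak80} and Baker and Harman \cite{BH81} gives $\sigma=2/h-\eps$ for $n\geq n_0(h,\eps)$. See \cite{BB93} for pairs of forms and \cite{Bak86} for a general account of the subject.

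In all of these results the number of variables must tend to infinity as $\eps\to0$. To our knowledge, the supremum of the admissible exponents in \eqref{eq:problem} had not been shown to equal $2/h$ for any fixed $n$ and $h$.

\subsection{The optimal exponent from many Weyl sums}

We prove \eqref{eq:problem} with $\sigma=2/h$ for all $n\geq38h+65$. There is no loss of $N^\eps$ or of a logarithm. The main theorem (Theorem~\ref{thm:main}) allows a different tolerance for each form, and is a special case of a statement about lattices and convex bodies (Theorem~\ref{thm:convex}). Proposition~\ref{prop:converse} shows that it is sharp for every choice of tolerances.

If there is no small solution, then a certain family of normalised Weyl sums has $\ell^1$ norm bounded from below. One could select the largest of these sums, but turning it into Diophantine information costs a small power of $N$, which we cannot afford. We use a whole level set instead: for some $J$ there are $J$ sums of size at least about $1/J$. The cost of using such a sum is a power of $J$, and this power can be made small by giving up a bounded number of variables. On the other hand, among $J$ frequencies we can find a few that satisfy no short linear relation. Eliminating these together gains a power of $J$, which pays for the cost. Finally, we arrange that the number of eliminations is bounded in terms of $h$, so that constants do not accumulate.

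Several ingredients come from earlier work. Induction on the dimension of a target lattice is due to Schmidt \cite{Sch77}. Maynard \cite{May21} exploited many large Weyl sums within such an induction, for polynomials in one variable. The comparison of the approximations arising from different frequencies is related to the repulsion arguments of Bentkus and G\"otze \cite{BG97}, M\"uller \cite{Mul05} and Rydin Myerson \cite{RM18}. Like theirs, our argument relies on Davenport's shrinking lemma. The passage from a real problem to a congruence is already present in \cite{SSS80}.

We state the main results in Section~\ref{sec:main} and carry out the induction in Section~\ref{sec:induction}. Sections~\ref{sec:congruences} and~\ref{sec:infinite} contain applications.

\section{Preliminaries}

\subsection{Lattices and Gauss sums}

Let $L$ be a lattice of rank $s$ in a Euclidean space. We write $\det L$ for its covolume in its own span, with $\det\{0\}=1$. We write $L^*$ for its dual lattice and $\lambda_1\leq\dots\leq\lambda_s$ for its successive minima. By Minkowski's second theorem and the existence of reduced bases, $L$ has a basis $v_1,\dots,v_s$ with
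\begin{equation}\label{eq:Minkowski}
|v_i|_2\approx\lambda_i\qquad\text{and}\qquad \lambda_1\cdots\lambda_s\approx\det L.
\end{equation}
We also use Mahler's transference inequality
\begin{equation}\label{eq:Mahler}
\lambda_1(L)\,\lambda_s(L^*)\lesssim1.
\end{equation}
These facts can be found in \cite[Chapters V and VIII]{Cas59}.

We need the following standard evaluation of the modulus of a Gauss sum. It is important for us that it involves no implied constant.

\begin{lma}\label{lma:Gauss}
Let $a$ be a positive integer, and let $Q$ be a quadratic form in $n$ variables such that $aQ$ has integer coefficients. Suppose that
\[
\gamma=a^{-n}\sum_{x\in\Z^n/a\Z^n}e(Q(x))\neq0.
\]
Then $Q$ is integer-valued on a lattice $R$ with $a\Z^n\subseteq R\subseteq\Z^n$ and $[\Z^n:R]=|\gamma|^{-2}$.
\end{lma}

\begin{proof}
Let $b(x,z)=Q(x+z)-Q(x)-Q(z)$, and let $R$ be the set of $z\in\Z^n$ such that $b(x,z)\in\Z$ for all $x\in\Z^n$. This is a lattice containing $a\Z^n$, and
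\[
|\gamma|^2=a^{-2n}\sum_{z\in\Z^n/a\Z^n}e(Q(z))\sum_{x\in\Z^n/a\Z^n}e(b(x,z))=a^{-n}\sum_{z\in R/a\Z^n}e(Q(z)).
\]
The function $e(Q(z))$ is a character of $R/a\Z^n$. Since $\gamma\neq0$ it is the trivial character, and so $|\gamma|^2=[\Z^n:R]^{-1}$.
\end{proof}

\subsection{Large Weyl sums}

Fix a smooth function $w\geq0$ supported in $[-1,1]$ with $\int w=1$. By Poisson summation, for integers $c$ and $1\leq a\leq M$,
\begin{equation}\label{eq:residues}
\sum_{j\equiv c\ (\mathrm{mod}\ a)}w(j/M)=\frac Ma\Big(1+O\big((a/M)^{20}\big)\Big).
\end{equation}
Let $M\geq2$ and $0<\eta\leq1$. We say that a real symmetric $d\times d$ matrix $A$ is \emph{$(\eta,M)$-resonant} if for some $\xi\in\R^d$,
\begin{equation}\label{eq:resonant}
\bigg|\sum_{t\in\Z^d}\prod_{i=1}^dw(t_i/M)\ e\big(\tfrac12\langle At,t\rangle+\langle\xi,t\rangle\big)\bigg|\geq\eta M^d.
\end{equation}
For $1\leq Z\leq M$ let
\[
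\mathcal D_A(Z)=\{x\in\Z^d:|x|<Z,\ \|Ax\|<Z/M^2\}.
\]
Davenport's shrinking lemma \cite[Lemma~12.6]{Dav05} gives, for every real symmetric $A$,
\begin{equation}\label{eq:Davenport}
\#\mathcal D_A(Z)\gtrsim(Z/M)^d\,\#\mathcal D_A(M).
\end{equation}

\begin{lma}\label{lma:Weyl}
If $A$ is $(\eta,M)$-resonant and $1\leq Z\leq M$, then $\#\mathcal D_A(Z)\gtrsim\eta^2Z^d$.
\end{lma}

\begin{proof}
Squaring \eqref{eq:resonant} and writing $x$ for the difference of the two summation variables,
\begin{align*}
\eta^2M^{2d}&\leq\sum_{|x|\leq2M}\ \prod_{i=1}^d\bigg|\sum_{j\in\Z}w\Big(\frac jM\Big)w\Big(\frac{j+x_i}M\Big)e\big(j(Ax)_i\big)\bigg|\\
&\lesssim M^d\sum_{|x|\leq2M}\ \prod_{i=1}^d\big(1+M\|(Ax)_i\|\big)^{-2},
\end{align*}
where the second line follows from Poisson summation. Cover $[-2M,2M]^d$ by $O(1)$ half-open cubes of side $M$, and cover $[-\frac12,\frac12)^d$ by a grid of half-open cubes of side $1/M$. Classify $x$ by the cube of the first kind containing $x$ and the cube of the second kind containing $Ax$ modulo $\Z^d$. Two points of the same class differ by an element of $\mathcal D_A(M)$, so each class has at most $\#\mathcal D_A(M)$ elements. Summing the weights over the classes gives $\eta^2M^d\lesssim\#\mathcal D_A(M)$. Now apply \eqref{eq:Davenport}.
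\end{proof}

The next lemma treats several matrices at once. Giving up $u$ dimensions replaces the loss $\eta^{-2r}$ by its $(u+1)$th root.

\begin{lma}\label{lma:common}
Let $r\geq1$ and $0\leq u<d$ be integers. There is $C=C(d,r)\geq1$ with the following property. If $A_1,\dots,A_r$ are $(\eta,M)$-resonant and
\[
C\eta^{-2r/(u+1)}\leq Z\leq M,
\]
then there are linearly independent $x_1,\dots,x_{d-u}\in\Z^d$ with $|x_i|\leq2Z$ and $\|A_jx_i\|\leq2Z/M^2$ for all $i$ and $j$.
\end{lma}

\begin{proof}
Write $\mathcal D_j=\mathcal D_{A_j}(Z)$. Choose $z_1,\dots,z_r$ independently and uniformly from the integer vectors of norm at most $2Z$. By Lemma~\ref{lma:Weyl}, a given integer vector of norm at most $Z$ belongs to $z_j+\mathcal D_j$ with probability $\gtrsim\eta^2$. Hence, for some choice of the $z_j$, the set
\[
\mathcal P=\{x\in\Z^d:|x|\leq Z\}\cap\bigcap_{j=1}^r(z_j+\mathcal D_j)
\]
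has $\gtrsim\eta^{2r}Z^d$ elements. An affine subspace of dimension $d-u-1$ projects injectively onto some $d-u-1$ coordinates, so it contains at most $(3Z)^{d-u-1}$ points of $\mathcal P$. If $C$ is large, no such subspace contains $\mathcal P$. Thus $\mathcal P-\mathcal P$ contains $d-u$ linearly independent vectors. They lie in $\mathcal D_j-\mathcal D_j$ for every $j$, which gives the stated bounds.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{A Dirichlet theorem for quadratic forms}

Our main theorem makes no assumption on the rank, signature or Diophantine type of the forms.

\begin{thm}\label{thm:main}
For each $h\geq1$ there is a constant $C_h\geq1$ such that the following holds. Let $Q_1,\dots,Q_h$ be real quadratic forms in $n\geq38h+65$ variables, and let $\delta_1,\dots,\delta_h\in(0,1)$. Then there is $x\in\Z^n$ with
\[
0<|x|\leq C_h(\delta_1\cdots\delta_h)^{-1/2}\qquad\text{and}\qquad\|Q_i(x)\|\leq\delta_i\quad(1\leq i\leq h).
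\]
In particular, for all $N\geq1$,
\begin{equation}\label{eq:main}
\min_{\substack{x\in\Z^n\\0<|x|\leq N}}\ \max_{1\leq i\leq h}\|Q_i(x)\|\leq(C_h/N)^{2/h}.
\end{equation}
\end{thm}

The bound \eqref{eq:main} is trivial if $N\leq C_h$, and otherwise follows by taking every $\delta_i$ equal to $(C_h/N)^{2/h}$. For $h=1$ it replaces $N^{-2+\eps}$ in \eqref{eq:SSS} by $N^{-2}$, and $n_0(\eps)$ by $103$.

Just as Dirichlet's theorem is a case of Minkowski's, Theorem~\ref{thm:main} is the case $\Gamma=\Z^h$, $D=\prod_i[-\delta_i,\delta_i]$ of the following result, which we prove in Section~\ref{sec:induction}.

\begin{thm}\label{thm:convex}
Let $\Gamma\subseteq\R^h$ be a lattice of full rank, and let $D\subseteq\R^h$ be a convex body, symmetric about the origin, with $D\cap\Gamma=\{0\}$. Let $\mathbf Q=(Q_1,\dots,Q_h)$ consist of real quadratic forms in $n\geq38h+65$ variables. Then there is $x\in\Z^n$ with
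\[
\mathbf Q(x)\in\Gamma+D\qquad\text{and}\qquad0<|x|\lesssim\Big(\frac{\det\Gamma}{\vol D}\Big)^{1/2},
\]
where the implied constant depends only on $h$.
\end{thm}

\subsection{A converse}

The familiar example of a sum of squares shows that only the constant in Theorem~\ref{thm:main} can be improved, however many variables are available.

\begin{prop}\label{prop:converse}
Let $n,h\geq1$ and $\delta_1,\dots,\delta_h\in(0,1)$. There are real quadratic forms $Q_1,\dots,Q_h$ in $n$ variables such that every non-zero $x\in\Z^n$ with $\|Q_i(x)\|\leq\delta_i$ for all $i$ satisfies $|x|\gtrsim(\delta_1\cdots\delta_h)^{-1/2}$.
\end{prop}

\begin{proof}
Let $q_i\geq1$ be the largest power of the $i$th prime that is less than $1/\delta_i$, so that $q_i\approx1/\delta_i$. Put $Q_i(x)=|x|_2^2/q_i$. The condition $\|Q_i(x)\|\leq\delta_i$ forces $q_i$ to divide $|x|_2^2$. The $q_i$ are pairwise coprime, so $|x|_2^2\geq q_1\cdots q_h$.
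\end{proof}

Some lower bound on $n$ is needed, as the following known example shows (compare \cite{HB16}). Let $q$ be an odd prime, $a$ a quadratic non-residue modulo $q$, and $b=\lfloor q^{1/3}\rfloor$. The form
\[
Q(x)=\frac{(x_1-bx_2)^2-a(x_2-bx_3)^2}{q}
\]
takes an integer value only if $x_1\equiv bx_2$ and $x_2\equiv bx_3$ modulo $q$. If $|x|<q^{2/3}/4$, then both congruences are equalities, and $x=x_3(b^2,b,1)$ must be zero. Thus the exponent $2$ fails for one form in three variables.

We do not determine the least number of variables for which Theorem~\ref{thm:main} holds. For $h=1$ it lies between $4$ and $103$, and we expect it to be much nearer the former.

\section{Frequency groups and the induction}\label{sec:induction}

\subsection{Frequency groups}

Eliminating frequencies turns inequalities into congruences, so the induction needs a setting that contains both.

A \emph{frequency group of rank $k\geq0$} is a finitely generated abelian group $X$, together with a homomorphism $\chi\mapsto\ov\chi$ into a $k$-dimensional Euclidean space $W$. We require that the kernel is finite, and that the image $\ov X$ is a lattice containing $k$ linearly independent vectors of length at most $1$. The kernel is then the torsion subgroup $X_\tors$. For any subgroup $Y\leq X$ we put
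\[
K(Y)=\frac{\#Y_\tors}{\det\ov Y},
\]
and we write $W_Y$ for the span of $\ov Y$. We always equip $X/Y$ with the homomorphism that sends $\chi+Y$ to the orthogonal projection of $\ov\chi$ onto $W_Y^\perp$.

\begin{lma}\label{lma:groups}
Let $X$ be a frequency group of rank $k$, let $Y\leq X$, and let $l=\dim W_Y$.
\begin{enumerate}
\item We have $K(X)\geq1$ and $\#\{\chi\in X:|\ov\chi|_2\leq1\}\lesssim K(X)$.
\item $X/Y$ is a frequency group of rank $k-l$, and $K(X/Y)=K(X)/K(Y)$. In particular, $K(Y)\leq K(X)$.
\item Suppose that $\chi_1,\dots,\chi_r$ generate $Y$. Let $\Rel=\{c\in\Z^r:\sum_jc_j\chi_j=0\}$, and let $\sigma_1,\dots,\sigma_l$ be the non-zero singular values of the map $U:\R^r\to W_Y$ given by $Uc=\sum_jc_j\ov\chi_j$. Then $\Rel$ is a lattice of rank $r-l$ spanning $\ker U$, and
\[
\det\Rel=K(Y)\,\sigma_1\cdots\sigma_l.
\]
\end{enumerate}
\end{lma}

\begin{proof}
(1) Hadamard's inequality gives $\det\ov X\leq1$. By \eqref{eq:Minkowski}, $\ov X$ has a fundamental domain of diameter $O(1)$, so it has $O(1/\det\ov X)$ points in the unit ball.

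(2) Let $\pi$ be the projection onto $W_Y^\perp$, and let $Y'=\{\chi\in X:\ov\chi\in W_Y\}$. Since $\ov{Y'}=\ov X\cap W_Y$ spans $W_Y$, the set $\pi\ov X$ is a lattice of full rank in $W_Y^\perp$, and $\det\ov X=\det\ov{Y'}\det\pi\ov X$. Its vectors of length at most $1$ span $W_Y^\perp$, because $\pi$ does not increase lengths. The kernel of $X/Y\to W_Y^\perp$ is $Y'/Y$, which has order
\[
\frac{\#X_\tors}{\#Y_\tors}\cdot\frac{\det\ov Y}{\det\ov{Y'}}.
\]
Dividing by $\det\pi\ov X$ gives the formula, and the inequality follows from (1).

(3) Let $\Rel'=\Z^r\cap\ker U$. Then $\Z^r/\Rel'\cong\ov Y$ and $\Rel'/\Rel\cong Y_\tors$. So both lattices have rank $r-l$, and $\det\Rel=\#Y_\tors\det\Rel'$. The projection of $\Z^r$ onto $(\ker U)^\perp$ has determinant $1/\det\Rel'$, and $U$ maps it bijectively onto $\ov Y$. Hence $\det\ov Y=\sigma_1\cdots\sigma_l/\det\Rel'$, and the result follows.
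\end{proof}

We detect solutions using a function with compactly supported Fourier transform.

\begin{lma}\label{lma:detect}
Let $W$ be a Euclidean space of dimension $k$. There are $C_1=C_1(k)$ and a function $\Phi:W\to\R$, supported in the unit ball, with $\Phi(0)=1$ and $|\Phi|\lesssim1$, such that the following holds. For every frequency group $X\to W$ and every homomorphism $\psi:X\to\R/\Z$, the sum
\[
\sum_{\chi\in X}\Phi(\ov\chi)e(\psi(\chi))
\]
is real. If it is positive, then there is $y\in W$ with $|y|_2\leq C_1$ and $\psi(\chi)\equiv\langle\ov\chi,y\rangle\pmod1$ for all $\chi\in X$.
\end{lma}

\begin{proof}
For $k=0$ this is orthogonality of characters. For $k\geq1$, take a non-zero, real, radial Schwartz function $\kappa$ whose Fourier transform is supported in the ball of radius $1/2$. If $C_1$ is large, then $(1-|y|_2^2/C_1^2)\kappa(y)^2$ has positive integral. Let $\varphi$ be the multiple of this function with integral $1$, and put $\Phi=\widehat\varphi$. This has the stated support and size, and $\varphi(y)\leq0$ for $|y|_2\geq C_1$.

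If $\psi$ is non-trivial on $X_\tors$, the sum vanishes. Otherwise $\psi(\chi)\equiv\langle\ov\chi,y_0\rangle$ for some $y_0\in W$, and by Poisson summation the sum equals
\[
K(X)\sum_{y\in y_0+\ov X^*}\varphi(y).
\]
If this is positive, then some $y\in y_0+\ov X^*$ has $|y|_2\leq C_1$.
\end{proof}

\subsection{Small solutions of quadratic systems}

Let $\mathcal Q_n$ be the additive group of functions $\Z^n\to\R/\Z$ obtained by reducing real quadratic forms modulo $1$. A form reduces to zero exactly when its coefficients are integers. A \emph{system of rank $k$ in $n$ variables} is a homomorphism $\chi\mapsto f_\chi$ from a frequency group $X$ of rank $k$ to $\mathcal Q_n$. A \emph{solution} is a pair $(x,y)$, with $x\in\Z^n\setminus\{0\}$ and $y\in W$, such that
\[
f_\chi(x)\equiv\langle\ov\chi,y\rangle\pmod1\qquad\text{for all }\chi\in X.
\]

We approach the exponent $1/2$ through two weaker exponents. For $k\geq0$ and $m\in\{0,1,2\}$ put
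\[
\beta_0=1,\qquad\beta_1=\frac58,\qquad\beta_2=\frac12,\qquad n(k,m)=38k+32m+1.
\]

\begin{prop}\label{prop:systems}
Let $k\geq0$ and $m\in\{0,1,2\}$. Every system of rank $k$ in $n\geq n(k,m)$ variables has a solution with
\[
|x|\lesssim K(X)^{\beta_m}\qquad\text{and}\qquad|y|_2\lesssim1,
\]
where the implied constants depend only on $k$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:convex}}

The statement is invariant under invertible linear maps of $\R^h$. Let $R_0$ be large in terms of $h$. By John's ellipsoid theorem we may assume that $D$ contains the ball of radius $R_0$ about the origin and is contained in the ball of radius $\sqrt hR_0$. Then $\vol D\approx1$ and $\lambda_1(\Gamma)\geq R_0$, so $\lambda_h(\Gamma^*)\leq1$ by \eqref{eq:Mahler}. Hence $X=\Gamma^*$, with its inclusion in $\R^h$, is a frequency group, and $K(X)=\det\Gamma$.

Apply Proposition~\ref{prop:systems} with $k=h$ and $m=2$ to $f_\chi=\langle\chi,\mathbf Q\rangle$, noting that $n(h,2)=38h+65$. We obtain $0<|x|\lesssim(\det\Gamma)^{1/2}$ and $|y|_2\leq R_0$ such that $\langle\chi,\mathbf Q(x)-y\rangle\in\Z$ for all $\chi\in\Gamma^*$. Thus $\mathbf Q(x)\in\Gamma+y\subseteq\Gamma+D$. \qed

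\subsection{Proof of Proposition~\ref{prop:systems}}

We use induction on $k+m$. If $k=m=0$, then $X$ is finite, and $x=(\#X,0,\dots,0)$, $y=0$ is a solution. So let $k+m\geq1$. By setting variables equal to zero we may assume that $n=n(k,m)\geq33$.

\subsubsection*{Step 1: Making the torsion cyclic}
Let $b\geq1$ be an integer and let $X[b]=\{\chi:b\chi=0\}$. The system $\chi\mapsto f_\chi(b\,\cdot)=f_{b^2\chi}$ vanishes on $X[b]$, so it descends to $X/X[b]$, which also has rank $k$. A solution $(x,y)$ of the new system gives the solution $(bx,y)$ of the old one. By Lemma~\ref{lma:groups}(2), it therefore suffices to treat the new system whenever
\[
b\leq(\#X[b])^{\beta_m}.
\]
If $m=0$, take $b=\#X_\tors$. If $m\geq1$ and $X_\tors$ is not cyclic, take $b$ to be its second largest invariant factor. Then $\#X[b]\geq b^2$, and $X_\tors/X[b]\cong bX_\tors$ is cyclic. Hence we may assume that
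\begin{equation}\label{eq:cyclic}
X_\tors\text{ is cyclic, and is trivial if }m=0.
\end{equation}

Put $K=K(X)$ and $N=C_0K^{\beta_m}$, where $C_0>1$ is sufficiently large in terms of $k$. All implied constants below are independent of $C_0$. It is enough to find a solution with
\begin{equation}\label{eq:goal}
|x|\lesssim N\qquad\text{and}\qquad|y|_2\lesssim1.
\end{equation}
We record the property of the exponents $\beta_m$ that we need:
\begin{equation}\label{eq:exponents}
\text{if $m\geq1$ and $G\geq N^{9/10}$, then}\quad(K/G)^{\beta_{m-1}}\leq NG^{-1/3}.
\end{equation}
For $m=2$ this follows from $K\leq N^2$ and $G^{7/24}\geq N^{1/4}$. For $m=1$ it follows from $K\leq N^{8/5}$ and $G^{2/3}\geq N^{3/5}$.

\subsubsection*{Step 2: Removing large Gauss sums}
Consider the pairs $(H,L)$, where $H\leq X_\tors$ and $L\subseteq\Z^n$ is a lattice, such that
\[
(\#H)\Z^n\subseteq L,\qquad[\Z^n:L]\leq(\#H)^5,\qquad f_\chi|_L=0\ \text{ for all }\chi\in H.
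\]
The pair $(\{0\},\Z^n)$ qualifies. Choose a pair with $\Lambda=\#H$ maximal, and put
\[
X_1=X/H,\qquad K_1=K(X_1)=K/\Lambda,\qquad d=n-14.
\]
The successive minima of $L$ lie in $[1,\Lambda]$ and have product $\lesssim\Lambda^5$, so $\lambda_d^{15}\lesssim\Lambda^5$. By \eqref{eq:Minkowski}, $L$ has a basis with
\begin{equation}\label{eq:basis}
|v_i|\lesssim\Lambda^{1/3}\quad(i\leq d),\qquad|v_i|\lesssim\Lambda\quad(i>d).
\end{equation}
Write $Vt=\sum_it_iv_i$. Then $p_\chi(t)=f_\chi(Vt)$ defines a system on $X_1$, and each solution $(t,y)$ of it gives a solution $(Vt,y)$ of the original system. We identify $\Z^d$ with $\Z^d\times\{0\}\subseteq\Z^n$.

If $\chi\in X_1$ has finite order $a\geq2$, then $ap_\chi=0$, and we claim that
\begin{equation}\label{eq:smallGauss}
\gamma(\chi):=a^{-n}\sum_{t\in\Z^n/a\Z^n}e(p_\chi(t))\qquad\text{satisfies}\qquad|\gamma(\chi)|<a^{-5/2}.
\end{equation}
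Otherwise, by Lemma~\ref{lma:Gauss}, $p_\chi$ vanishes on a lattice $R\supseteq a\Z^n$ of index at most $a^5$. Let $H'\leq X_\tors$ be the preimage of the group generated by $\chi$. Then $\#H'=a\Lambda$ and the pair $(H',VR)$ qualifies, contradicting maximality.

Suppose that $\Lambda\geq N^{9/10}$. Then $m\geq1$ by \eqref{eq:cyclic}, and $d\geq n(k,m-1)$. Apply the induction hypothesis for $(k,m-1)$ to the restriction of the system $p$ to $\Z^d$. By \eqref{eq:basis} and \eqref{eq:exponents}, the resulting solution has
\[
|Vt|\lesssim\Lambda^{1/3}(K/\Lambda)^{\beta_{m-1}}\leq N,
\]
which proves \eqref{eq:goal}. From now on we assume that $\Lambda<N^{9/10}$, and we set
\[
M=N\Lambda^{-1/3},\qquad P=N/\Lambda,\qquad B=P^{9/10}.
\]
These parameters satisfy
\begin{equation}\label{eq:parameters}
M\geq P>N^{1/10},\qquad M>N^{7/10},\qquad\Lambda B\geq N^{9/10},\qquad M^2\geq C_0^2K_1.
\end{equation}

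\subsubsection*{Step 3: Finding many large Weyl sums}
Let $M_i=M$ for $i\leq d$ and $M_i=P$ for $i>d$. Define
\[
\omega(t)=\prod_{i=1}^nw(t_i/M_i),\qquad\Omega=\sum_{t\in\Z^n}\omega(t),\qquad\theta(\chi)=\frac1\Omega\sum_{t\in\Z^n}\omega(t)e(p_\chi(t)).
\]
By \eqref{eq:basis}, $|Vt|\lesssim N$ on the support of $\omega$. Apply Lemma~\ref{lma:detect} to $\psi(\chi)=p_\chi(t)$. Either \eqref{eq:goal} holds and we are done, or
\[
\sum_{\chi\in X_1}\Phi(\ov\chi)e(p_\chi(t))\leq0
\]
for every non-zero $t$ in the support of $\omega$. Assume the latter. For $t=0$ the sum is $\lesssim K_1\leq N^2$ by Lemma~\ref{lma:groups}(1). Since $\Omega\gtrsim M^d\geq N^3$, averaging over $t$ gives
\begin{equation}\label{eq:negative}
\sum_{\chi\in X_1}\Phi(\ov\chi)\theta(\chi)\leq O(N^{-1}).
\end{equation}

The term $\chi=0$ equals $1$. If $\chi$ has order $a$ with $2\leq a\leq B$, then $\Phi(\ov\chi)=1$ and $p_\chi$ is periodic modulo $a$, so \eqref{eq:residues} gives $\theta(\chi)=\gamma(\chi)+O(P^{-2})$. The torsion subgroup of $X_1$ is cyclic, so it has at most $\phi(a)$ elements of order $a$, where $\phi$ is Euler's function. By \eqref{eq:smallGauss}, the total contribution of these $\chi$ is at most
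\[
\sum_{a\geq2}\frac{\phi(a)}{a^{5/2}}+O(B^2P^{-2})=\frac{\zeta(3/2)}{\zeta(5/2)}-1+O(P^{-1/5})\leq0.95+O(N^{-1/50})
\]
in absolute value. Here we used $\zeta(3/2)<2.613$ and $\zeta(5/2)>1.341$.

Let $\mathcal M$ be the finite set of $\chi\in X_1$ with $|\ov\chi|_2\leq1$ whose order is infinite or greater than $B$. As $C_0$ is large, \eqref{eq:negative} now implies that $\sum_{\chi\in\mathcal M}|\theta(\chi)|\gtrsim1$. Arrange the terms in decreasing order and compare them with the convergent series $\sum_jj^{-1-1/n}$. This gives an integer $J\geq1$ and a set $\mathcal S\subseteq\mathcal M$ such that
\begin{equation}\label{eq:level}
\#\mathcal S=J\qquad\text{and}\qquad|\theta(\chi)|\gtrsim J^{-1-1/n}\quad\text{for all }\chi\in\mathcal S.
\end{equation}

\subsubsection*{Step 4: Choosing frequencies with no short relation}
Let $l\leq k$ be the dimension of the span of $\{\ov\chi:\chi\in\mathcal S\}$. If $l=0$, then $\mathcal S$ consists of non-zero torsion elements, so $m\geq1$ by \eqref{eq:cyclic}. Define $r,s,\tau,u$ as follows:
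\[
\begin{array}{c|cccc}
 & r & s & \tau & u\\ \hline
l\geq1 & 2l+1 & l+1 & (l+1)/2 & 16l+8\\
l=0 & 2 & 2 & 2/3 & 18
\end{array}
\]
In both cases
\begin{equation}\label{eq:rstu}
s=r-l,\qquad\tau\leq s/2\leq s-1,\qquad u\tau=2r(r+1).
\end{equation}
The number of variables that we shall keep is $n'=d-u=n-14-u$. It satisfies
\begin{equation}\label{eq:variables}
n'\geq n(k-l,m)\quad\text{if }l\geq1,\qquad n'=n(k,m-1)\quad\text{if }l=0.
\end{equation}
In particular $u<d$.

Put $T=\max\{1,\frac13J^{1/(r+1)}\}$. We claim that there are $\chi_1,\dots,\chi_r\in\mathcal S$, not necessarily distinct, such that $\ov\chi_1,\dots,\ov\chi_l$ are linearly independent and every non-zero $c\in\Z^r$ with $\sum_jc_j\chi_j=0$ has $|c|\geq T$. First choose $\chi_1,\dots,\chi_l$ with independent images. If $T=1$, choose the rest arbitrarily. If $T>1$, choose $\chi_i$ successively for $l<i\leq r$, avoiding all solutions $\chi$ of the equations
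\[
b\chi=\sum_{j<i}c_j\chi_j\qquad(b,c_j\in\Z,\quad1\leq b<T,\quad|c_j|<T).
\]
There are fewer than $T(3T)^{r-1}$ such equations. Each has at most $b<T$ solutions, because the torsion is cyclic. So fewer than $(3T)^{r+1}=J$ elements are excluded, and the choice is possible. The last non-zero coefficient of any relation has index greater than $l$, and the claim follows.

Let $Y\leq X_1$ be generated by $\chi_1,\dots,\chi_r$, and let $\Rel$ and $U$ be as in Lemma~\ref{lma:groups}(3). Let $\rho$ be the least non-zero singular value of $U$, with $\rho=1$ if $l=0$. All the singular values are at most $\sqrt r$, since $|\ov\chi_j|_2\leq1$. The lattice $\Rel$ has rank $s$, and all of its successive minima are at least $T$. Therefore \eqref{eq:Minkowski} and Lemma~\ref{lma:groups} give
\begin{equation}\label{eq:gain}
T^s\lesssim\det\Rel\lesssim\rho K(Y)\lesssim K_1.
\end{equation}
By \eqref{eq:Minkowski} again, $\Rel$ has a basis of vectors $c$ with
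\begin{equation}\label{eq:shortbasis}
|c|\lesssim\frac{\det\Rel}{T^{s-1}}\lesssim\frac{K_1}{T^{s-1}}.
\end{equation}

\subsubsection*{Step 5: Lifting the chosen forms}
For $1\leq j\leq r$, choose a real symmetric $d\times d$ matrix $A_j$ such that $p_{\chi_j}(t)\equiv\frac12\langle A_jt,t\rangle$ for $t\in\Z^d$. Fixing the last $14$ coordinates of $t$ in the sum defining $\theta(\chi_j)$ only adds linear and constant terms to this phase. So by \eqref{eq:level} and the pigeonhole principle, every $A_j$ is $(\eta,M)$-resonant for some $\eta\approx J^{-1-1/n}$. Since $1+1/n\leq(u+1)/u$, \eqref{eq:rstu} gives
\[
\eta^{-2r/(u+1)}\lesssim J^{2r/u}=J^{\tau/(r+1)}\lesssim T^\tau.
\]
Thus the lower bound required in Lemma~\ref{lma:common} holds for some $Z\approx T^\tau$. By \eqref{eq:gain} and \eqref{eq:parameters},
\[
Z\lesssim T^{s/2}\lesssim K_1^{1/2}\leq M/C_0,
\]
so $Z\leq M$ as well. We obtain linearly independent $x_1,\dots,x_{n'}\in\Z^d$ and vectors $e_{ji}\in\R^d$ with
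\[
|x_i|\leq2Z,\qquad A_jx_i-e_{ji}\in\Z^d,\qquad|e_{ji}|\leq2Z/M^2.
\]

Let $c$ be one of the basis vectors in \eqref{eq:shortbasis}. Since $\sum_jc_jp_{\chi_j}=0$, the matrix $\sum_jc_jA_j$ has integer entries, and hence $\sum_jc_je_{ji}\in\Z^d$ for each $i$. On the other hand, as $\tau\leq s-1$,
\[
\Big|\sum_jc_je_{ji}\Big|\lesssim\frac{K_1}{T^{s-1}}\cdot\frac{T^\tau}{M^2}\leq C_0^{-2}.
\]
Since $C_0$ is large, this integer vector is zero. As $\Rel$ spans $\ker U$, we conclude that
\begin{equation}\label{eq:exact}
\sum_jc_je_{ji}=0\qquad\text{for all $c\in\ker U$ and all $i$}.
\end{equation}

For $z\in\Z^{n'}$ define
\[
t(z)=2\sum_iz_ix_i,\qquad E_j(z)=2\sum_{i,i'}z_iz_{i'}\langle e_{ji},x_{i'}\rangle.
\]
Then $|E_j(z)|\lesssim Z^2M^{-2}|z|^2$, and
\[
p_{\chi_j}(t(z))\equiv2\sum_{i,i'}z_iz_{i'}\langle A_jx_i,x_{i'}\rangle\equiv E_j(z)\pmod1.
\]
By \eqref{eq:exact}, the vector $(E_1(z),\dots,E_r(z))$ is orthogonal to $\ker U$. It therefore lies in the range of the adjoint $U^*:W_Y\to\R^r$, which is given by $U^*y=(\langle\ov\chi_j,y\rangle)_j$ and satisfies $|U^*y|_2\geq\rho|y|_2$. Inverting $U^*$ on its range gives a $W_Y$-valued quadratic form $E$ with
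\begin{equation}\label{eq:lift}
p_{\chi_j}(t(z))\equiv\langle\ov\chi_j,E(z)\rangle\pmod1\qquad\text{and}\qquad|E(z)|_2\lesssim\frac{Z^2|z|^2}{\rho M^2}.
\end{equation}
When $l=0$, this just says that each $p_{\chi_j}(t(z))$ vanishes.

\subsubsection*{Step 6: Passing to the quotient}
The formula
\[
f'_\chi(z)=p_\chi(t(z))-\langle\ov\chi,E(z)\rangle\pmod 1
\]
defines a homomorphism $X_1\to\mathcal Q_{n'}$, which vanishes on $Y$ by \eqref{eq:lift}. It is therefore a system on $X_2=X_1/Y$, a frequency group of rank $k-l$. We claim that this system has a solution $(z,y')$ with
\begin{equation}\label{eq:zbound}
|z|\lesssim\rho^{1/2}M/Z\qquad\text{and}\qquad|y'|_2\lesssim1.
\end{equation}

Suppose first that $l\geq1$. By \eqref{eq:variables} we may apply the induction hypothesis for $(k-l,m)$. Lemma~\ref{lma:groups}(2) and \eqref{eq:gain} give $K(X_2)\lesssim\rho K/(\Lambda T^s)$. Since $\rho/(\Lambda T^s)\lesssim1$ and $\beta_m\geq1/2$, we get a solution with
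\[
|z|\lesssim K(X_2)^{\beta_m}\lesssim K^{\beta_m}\Big(\frac{\rho}{\Lambda T^s}\Big)^{1/2}\leq\frac{\rho^{1/2}M}{T^{s/2}}\approx\frac{\rho^{1/2}M}{Z}.
\]

Suppose now that $l=0$. By \eqref{eq:variables} we may apply the induction hypothesis for $(k,m-1)$. The group $Y$ is finite and contains an element of $\mathcal M$, so $K(Y)=\#Y>B$. Hence $G=\Lambda\,\#Y$ is at least $N^{9/10}$ by \eqref{eq:parameters}, and $K(X_2)=K/G$. Moreover $Z\approx T^{2/3}\lesssim(\#Y)^{1/3}$ by \eqref{eq:gain}. Using \eqref{eq:exponents}, we get a solution with
\[
|z|\lesssim(K/G)^{\beta_{m-1}}\leq NG^{-1/3}=M(\#Y)^{-1/3}\lesssim M/Z.
\]
This proves \eqref{eq:zbound} in both cases.

Finally, put $x=Vt(z)$ and $y=y'+E(z)$. Since $y'\in W_Y^\perp$, its inner product with $\ov\chi$ is unchanged by projecting $\ov\chi$ onto $W_Y^\perp$. Hence $p_\chi(t(z))\equiv\langle\ov\chi,y\rangle$ for all $\chi\in X_1$. Also $x\neq0$, because $z\neq0$ and the $x_i$ are linearly independent. So $(x,y)$ is a solution of the original system. As $t(z)\in\Z^d$, the bounds \eqref{eq:basis}, \eqref{eq:lift} and \eqref{eq:zbound} give
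\[
|x|\lesssim\Lambda^{1/3}Z|z|\lesssim\Lambda^{1/3}M=N\qquad\text{and}\qquad|y|_2\leq|y'|_2+|E(z)|_2\lesssim1.
\]
This is \eqref{eq:goal}, and the induction is complete. \qed

\section{Application 1: Systems of quadratic congruences}\label{sec:congruences}

Schinzel, Schlickewei and Schmidt \cite{SSS80} proved that a quadratic congruence modulo $q$ in $n\geq3$ variables has a non-zero solution with $|x|\leq q^{1/2+1/(2(n-1))}$. Smaller exponents were obtained by Heath-Brown \cite{HB91}. Cochrane \cite{Coc91} proved the bound $O(q^{1/2})$ when $q$ is prime and $n\geq4$. In many variables, Theorem~\ref{thm:main} gives a bound of this strength for systems with arbitrary moduli.

\begin{cor}\label{cor:congruences}
Let $F_1,\dots,F_h$ be quadratic forms with integer coefficients in $n\geq38h+65$ variables, and let $q_1,\dots,q_h$ be positive integers. Then there is $x\in\Z^n$ with
\[
F_i(x)\equiv0\pmod{q_i}\quad(1\leq i\leq h)\qquad\text{and}\qquad0<|x|\leq2^{h/2}C_h\,(q_1\cdots q_h)^{1/2}.
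\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $Q_i=F_i/q_i$ and $\delta_i=1/(2q_i)$. A multiple of $1/q_i$ that is within $1/(2q_i)$ of an integer is itself an integer.
\end{proof}

When the moduli are pairwise coprime, the choice $F_i(x)=|x|_2^2$ shows that the bound has the right order of magnitude.

\section{Application 2: Infinitely many good approximations}\label{sec:infinite}

Since \eqref{eq:main} loses only a constant, it also determines the best rate of approximation that every system of forms achieves infinitely often.

\begin{cor}\label{cor:infinite}
Let $n\geq38h+65$. For any real quadratic forms $Q_1,\dots,Q_h$ in $n$ variables, there are infinitely many $x\in\Z^n\setminus\{0\}$ with
\[
\max_{1\leq i\leq h}\|Q_i(x)\|\leq(C_h/|x|)^{2/h}.
\]
On the other hand, there are forms for which $\max_i\|Q_i(x)\|\gtrsim|x|^{-2/h}$ for all $x\in\Z^n\setminus\{0\}$.
\end{cor}

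\begin{proof}
If some non-zero $x$ makes every $Q_i(x)$ an integer, take its multiples. Otherwise let $x_N$ attain the minimum in \eqref{eq:main}. It satisfies the required inequality because $|x_N|\leq N$. The numbers $\max_i\|Q_i(x_N)\|$ are positive and tend to $0$, so infinitely many of the $x_N$ are distinct.

For the second statement, let $(\alpha_1,\dots,\alpha_h)$ be a badly approximable vector, so that $\max_i\|j\alpha_i\|\gtrsim j^{-1/h}$ for all positive integers $j$. A classical example is $\alpha_i=2^{i/(h+1)}$. Now take $Q_i(x)=\alpha_i|x|_2^2$.
\end{proof}

\end{document}
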